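\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BA}{{\mathbb A}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\Fp}{{\mathfrak p}}
\newcommand{\Fg}{{\mathfrak g}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\PGL}{{\mathrm{PGL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\SO}{{\mathrm{SO}}}
\newcommand{\Sp}{{\mathrm{Sp}}}
\newcommand{\Ind}{{\mathrm{Ind}}}
\newcommand{\ul}{\underline}
\newcommand{\bs}{\backslash}
\newcommand{\pmin}{\ul{p}_{\min}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

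\begin{document}

\title[Wave Front Sets of Global A-Packets: Lower Bound]
{The Optimal Lower Bound for Wave Front Sets of Global Arthur Packets of Saito--Kurokawa Type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Jiang and Liu bounded the wave front set of a global Arthur packet from above by the dual of its Arthur $\SL_2$. We find the best possible bound from below for split $\SO_{2n+1}$ and the smallest non-trivial Arthur $\SL_2$, for which the upper bound is the subregular orbit. The answer is the least orbit that can be maximal for any cusp form on the group. Its largest Jordan block has size $3$ if the number field has a real place. Over a totally imaginary field, where we treat even triangular numbers $n$, the size is about $\sqrt{2n}$. The proof shows that root numbers can force all automorphic members of a packet to share an arbitrarily prescribed local component.
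\end{abstract}

\maketitle

\section{Introduction}

The size of an automorphic representation is measured by the nilpotent orbits along which it has non-zero Fourier coefficients. These orbits decide which Rankin--Selberg integrals and which descents can be applied to it. Arthur's classification supplies a second measure, the Arthur $\SL_2$, which can be read off from Hecke eigenvalues. Individual members of a global Arthur packet can be much smaller than their Arthur $\SL_2$ suggests. The expectation has been that the packet as a whole is not. This paper determines how small a whole packet can be, in the case closest to the tempered one.

Let $k$ be a number field with adele ring $\BA$, and let $G_n$ be the split group $\SO_{2n+1}$ over $k$. For an irreducible automorphic representation $\pi$ of $G_n(\BA)$, write $\Fp(\pi)$ for the set of partitions of $2n+1$ attached to nilpotent orbits that support a non-zero Fourier coefficient of $\pi$ (see Section \ref{sec-FC}). Write $\Fp^m(\pi)$ for the set of its maximal elements in the dominance order.

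A discrete global Arthur parameter of $G_n$ is a formal sum
\[
\psi=(\tau_1,b_1)\boxplus\cdots\boxplus(\tau_t,b_t)
\]
of distinct pairs. Here $\tau_i$ is a self-dual cuspidal representation of $\GL_{n_i}(\BA)$, symplectic for odd $b_i$ and orthogonal for even $b_i$, and $\sum n_ib_i=2n$. The Arthur $\SL_2$ has Jordan type $\ul p(\psi)=[b_1^{n_1}\cdots b_t^{n_t}]$. The component group $\CS_\psi$ is generated by commuting involutions, one for each summand, whose product is $1$. It maps to the local component groups $\CS_{\psi_v}$, and it carries a character $\epsilon_\psi$ defined by root numbers. Each member $\pi_v$ of the local packet $\Pi_{\psi_v}$ defines a character $\langle\cdot,\pi_v\rangle$ of $\CS_{\psi_v}$.

\begin{thm}[{\cite[Theorem 1.5.2]{Ar13}}]\label{thm-Arthur}
Let $\Pi_\psi(\epsilon_\psi)$ consist of the restricted tensor products $\pi=\otimes_v\pi_v$ with $\pi_v\in\Pi_{\psi_v}$ and $\prod_v\langle\cdot,\pi_v\rangle=\epsilon_\psi$ on $\CS_\psi$. Then
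\[
L^2_{\mathrm{disc}}(G_n(k)\bs G_n(\BA))\cong\bigoplus_\psi\ \bigoplus_{\pi\in\Pi_\psi(\epsilon_\psi)}\pi .
\]
\end{thm}

We call $\Pi_\psi(\epsilon_\psi)$ the automorphic packet of $\psi$. Let $\eta$ be the Barbasch--Vogan--Spaltenstein duality from symplectic partitions of $2n$ to orthogonal partitions of $2n+1$. It adds $1$ to the largest part, takes the orthogonal collapse, and transposes. For $G_n$, Jiang's conjecture reads as follows.

\begin{conj}[{\cite[Conjecture 4.2]{J14}}]\label{conj}
\begin{enumerate}
\item[(a)] If $\pi\in\Pi_\psi(\epsilon_\psi)$ and $\ul p\in\Fp^m(\pi)$, then $\ul p\le\eta(\ul p(\psi))$.
\item[(b)] Equality holds for some $\pi$ and some $\ul p$.
\end{enumerate}
\end{conj}

Part (a) is the theorem of Jiang and Liu \cite{JL21}, who obtain it from one unramified place. For generic $\psi$, part (b) follows from automorphic descent (\cite{GRS11}, \cite{JL16}). Local analogues are studied in \cite{LS26}, \cite{AC26} and \cite{AIMV26}. The character $\epsilon_\psi$ plays no role in these results. It does matter in (b), because it may exclude the products of the largest local members. The question is how much can be lost in this way.

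The first non-generic parameters are those of \emph{Saito--Kurokawa type}, for which $\ul p(\psi)=[2\,1^{2n-2}]$. More generally we consider the hooks $[(2b)\,1^{2n-2b}]$, whose duals are
\[
\eta([(2b)\,1^{2n-2b}])=[(2n-2b+1)\,1^{2b}].
\]
For $b=1$ this is the subregular partition. We define a partition $\pmin$ of $2n+1$ and an integer $b_{\max}$ in two cases.

\smallskip
\noindent\textbf{Case (R):} $k$ has a real place and $n\ge2$. Put $a=\lceil n/2\rceil$, $b_{\max}=\lfloor n/2\rfloor$, and
\begin{equation}\label{pR}
\pmin=[3^a\,1^{2n+1-3a}].
\end{equation}

\noindent\textbf{Case (I):} $k$ is totally imaginary and $n=r(r+1)/2$ is even and positive. Put $b_{\max}=r$ and
\begin{equation}\label{pI}
\pmin=\begin{cases}
[r^3\,(r-2)^4\cdots3^4\,1^4],& r\text{ odd},\\
[(r+1)\,(r-1)^4\cdots3^4\,1^4],& r\text{ even}.
\end{cases}
\end{equation}

\begin{thm}[Main Theorem]\label{main}
Assume Case (R) or Case (I).
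\begin{enumerate}
\item Let $\psi$ be of Saito--Kurokawa type. If $\Pi_\psi(\epsilon_\psi)$ is non-empty, then there are $\pi\in\Pi_\psi(\epsilon_\psi)$ and $\ul p\in\Fp^m(\pi)$ with $\ul p\ge\pmin$.
\item Let $1\le b\le b_{\max}$. There are infinitely many $\psi$ with $\ul p(\psi)=[(2b)\,1^{2n-2b}]$ such that $\Pi_\psi(\epsilon_\psi)$ is non-empty, consists of cuspidal representations, and satisfies
\[
\Fp^m(\pi)=\{\pmin\}\qquad\text{for every }\pi\in\Pi_\psi(\epsilon_\psi).
\]
\end{enumerate}
\end{thm}

Every maximal partition of every cuspidal representation of $G_n(\BA)$ dominates $\pmin$ (Proposition \ref{cusp}). The packets in (2) are therefore as small as cusp forms can be, even when Conjecture \ref{conj}(b) predicts the subregular orbit. In Case (R) the predicted orbit then has dimension $2n^2-2$, while the actual one has dimension $\frac54n^2+O(n)$. Over every number field, the ratio of the actual to the predicted largest part can be arbitrarily close to $0$. Hence no bounded correction of $\eta(\ul p(\psi))$ repairs (b). Since $\pmin$ does not depend on $b$, the Fourier coefficients of a whole packet also fail to determine $\eta(\ul p(\psi))$.

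The idea of the proof is to concentrate the multiplicity formula at a single place $w$. We take
\[
\psi=(\tau_1,1)\boxplus\cdots\boxplus(\tau_m,1)\boxplus(1,2b),
\]
where each $\tau_i$ has a local parameter of the form $\xi\oplus\xi^\vee$ at every $v\ne w$. Such a place is invisible to $\CS_\psi$, but it contributes $\det\xi(-1)$ to the root number of $\tau_i$. We can thus choose $\epsilon_\psi$ at will, and only the component at $w$ can match it. At a finite place this gives the following result. Here $S_d$ is the $d$-dimensional irreducible representation of $\SL_2(\BC)$.

\begin{thm}\label{force}
Let $k$ be any number field, $w$ any finite place, and $1\le b<n$. Let $\phi$ be a discrete $L$-parameter of $G_{n-b}(k_w)$ not containing $1\otimes S_{2b}$. Let $\sigma$ be any member of the local Arthur packet of $G_n(k_w)$ with parameter $(\phi\otimes S_1)\oplus(1\otimes S_1\otimes S_{2b})$. Then there are infinitely many $\psi$ with $\ul p(\psi)=[(2b)\,1^{2n-2b}]$ such that $\Pi_\psi(\epsilon_\psi)$ is non-empty and $\pi_w\cong\sigma$ for every $\pi\in\Pi_\psi(\epsilon_\psi)$.
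\end{thm}

In Case (I) we take for $\sigma$ a unipotent supercuspidal representation. In Case (R) we force a small discrete series representation at a real place.

The selection of local components by root numbers goes back to Waldspurger \cite{W91} and to Piatetski-Shapiro's study of the Saito--Kurokawa lifting \cite{PS83}. There $n=2$, and $\pmin$ is itself subregular, so no loss is visible. In level one over $\BQ$, the reduction of the multiplicity formula to the real place is used systematically in \cite{CR15}, \cite{Tai17} and \cite{CL19}. The partition \eqref{pR} as a lower bound for cusp forms, and the use of the Hasse--Minkowski theorem over totally imaginary fields, come from \cite{JL18}. Our globalization adapts the weak containment method of \cite{BS91} and its combination with bounds towards the Ramanujan conjecture in \cite[Appendix A]{ILM17}.

We do not determine the wave front set of an arbitrary packet, and we do not treat the other classical groups. Over totally imaginary fields the optimal bound is proved only for the ranks in Case (I). Like \cite{JL21}, we take the results of \cite{Ar13} as given.

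Section \ref{sec-FC} reviews Fourier coefficients and proves the lower bound for cusp forms. Section \ref{sec-local} describes the local packets that we need. Section \ref{sec-global} deduces Theorems \ref{force} and \ref{main}(2) from a globalization result, Theorem \ref{glob}, which is proved in Sections \ref{sec-finite} and \ref{sec-real}. Section \ref{sec-res} treats packets with a residual member and proves Theorem \ref{main}(1).

\section{Fourier coefficients and nilpotent orbits}\label{sec-FC}

We use the language of \cite{GGS17}. Let $\Fg$ be the Lie algebra of $G_n$, with Killing form $B$, and fix a non-trivial character $\mathbf e$ of $k\bs\BA$. A \emph{Whittaker pair} $(s,u)$ in $\Fg(k)$ consists of a semisimple $s$ whose adjoint eigenvalues are rational and a nilpotent $u$ with $[s,u]=-2u$. It is \emph{neutral} if it is part of an $\mathfrak{sl}_2$-triple. Let $N_{s,u}$ be the unipotent group whose Lie algebra is the radical of the form $B(u,[X,Y])$ on $\Fg^s_{\ge1}$. For an automorphic form $f$, put
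\[
\CF_{s,u}(f)(g)=\int_{N_{s,u}(k)\bs N_{s,u}(\BA)}f(xg)\,\mathbf e(-B(u,\log x))\,dx .
\]
Then $\Fp(\pi)$ is the set of Jordan types of those $u$ for which $\CF_{s,u}(\pi)\ne0$ for a neutral pair $(s,u)$.

\begin{thm}[\cite{GGS17}, \cite{GGS21}]\label{GGS}
Let $\pi$ be an irreducible automorphic representation of $G_n(\BA)$.
\begin{enumerate}
\item If $\CF_{s,u}(\pi)\neq0$ for some Whittaker pair, then the Jordan type of $u$ lies in $\Fp(\pi)$.
\item Suppose that $\pi$ is cuspidal, that $\CF_{s,u}(\pi)\ne0$ for a neutral pair, and that the Jordan type of $u$ lies in $\Fp^m(\pi)$. Then $u$ lies in no proper $k$-Levi subalgebra. Equivalently, no non-trivial $k$-split torus centralizes its $\mathfrak{sl}_2$-triple.
\end{enumerate}
\end{thm}

A non-zero $\CF_{s,u}(\pi)$ gives a non-zero generalized Whittaker functional on each local component. The theorems of M{\oe}glin--Waldspurger \cite{MW87} and Matumoto \cite{Ma87} therefore yield the next lemma.

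\begin{lem}\label{local}
Let $\ul p\in\Fp(\pi)$.
\begin{enumerate}
\item If $w$ is finite of odd residue characteristic, then $\ul p$ is dominated by the Jordan type of an orbit occurring in the local character expansion of $\pi_w$.
\item If $w$ is real, then the complex orbit of type $\ul p$ lies in the associated variety of the annihilator of $\pi_w$.
\end{enumerate}
\end{lem}

\begin{prop}\label{cusp}
Assume Case (R) or Case (I). If $\pi$ is a cuspidal representation of $G_n(\BA)$ and $\ul p\in\Fp^m(\pi)$, then $\ul p\ge\pmin$.
\end{prop}

\begin{proof}
Choose $u$ of type $\ul p$ as in Theorem \ref{GGS}(2). Under its $\mathfrak{sl}_2$-triple the defining quadratic space decomposes as $V=\bigoplus_jS_j\otimes M_j$. The space $M_j$ is symplectic for even $j$ and quadratic for odd $j$. The connected centralizer of the triple is the product of the groups $\Sp(M_j)$ and $\SO(M_j)$. Thus $M_j=0$ for even $j$, and $M_j$ is anisotropic for odd $j$. Write $\ul p=[p_1\cdots p_\ell]$ with $p_1\ge\cdots\ge p_\ell>0$. All $p_i$ are odd, and so is $\ell$.

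\emph{Case (R).} The space $V$ is the sum of a hyperbolic space and a space $M$ of dimension $\ell$, where $M$ is an orthogonal sum of rescalings of the $M_j$. As $V$ is split, $M$ has a totally isotropic subspace of dimension $(\ell-1)/2$. This subspace meets $M_1$ trivially, so $\dim M_1\le(\ell+1)/2$. Hence
\[
2n+1\ge3\ell-2\dim M_1\ge2\ell-1 .
\]
It follows that $\ell$ is at most the largest odd integer not exceeding $n+1$, which is $2n+1-2a$.

Let $1\le i\le\ell$. If $p_i\ge3$, then $p_1+\cdots+p_i\ge3i$. If $p_i=1$, then
\[
p_1+\cdots+p_i=2n+1-(\ell-i)\ge2a+i .
\]
The $i$-th partial sum of $\pmin$ is $\min(3i,2a+i)$. Thus $\ul p\ge\pmin$.

\emph{Case (I).} By the Hasse--Minkowski theorem, $\dim M_j\le4$ for all $j$. Write $\pmin=[q_1q_2\cdots]$, and extend both partitions by zeros. Suppose that some partial sum of $\ul p$ is smaller than the corresponding one of $\pmin$, and let $i$ be the first such index. Then $0<p_i<q_i$, so $p_i\le q_i-2$.

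No part of $\ul p$ occurs more than four times, whereas each positive odd integer below $q_1$ occurs exactly four times in $\pmin$. For every $j\ge0$ with $p_{i+j}>0$ we therefore have
\[
p_{i+j}\le q_i-2-2\lfloor j/4\rfloor\le q_{i+j}.
\]
This gives $\sum p_j<\sum q_j$, a contradiction.
\end{proof}

\section{Local Arthur packets with small members}\label{sec-local}

\subsection{Finite places}
Let $F$ be a $p$-adic field. A local Arthur parameter is a representation of $W_F\times\SL_2(\BC)\times\SL_2(\BC)$, the last factor being Arthur's. A parameter $\psi=\bigoplus_i\rho_i\otimes S_{d_i}\otimes S_{c_i}$ of $G_n(F)$ is \emph{elementary} if $\min(d_i,c_i)=1$ for all $i$ and
\[
\psi_\Delta=\bigoplus_i\rho_i\otimes S_{d_ic_i}
\]
is a sum of distinct irreducible symplectic representations.

\begin{thm}[\cite{M06}; see also \cite{X17}]\label{elem}
If $\psi$ is elementary, then $\sigma\mapsto\langle\cdot,\sigma\rangle$ is a bijection from $\Pi_\psi$ onto the character group of $\CS_\psi$. Moreover, $\Pi_\psi$ contains every supercuspidal representation of $G_n(F)$ with $L$-parameter $\psi_\Delta$.
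\end{thm}

\begin{thm}[\cite{W18}, \cite{CMO24}]\label{unip}
Let $n=r(r+1)/2$ be even, and let $p$ be sufficiently large in terms of $n$. Then $G_n(F)$ has a unipotent supercuspidal representation $\sigma_r$ with $L$-parameter $S_2\oplus S_4\oplus\cdots\oplus S_{2r}$. Every orbit in its local character expansion has Jordan type at most $\eta([(2r)(2r-2)\cdots2])$.
\end{thm}

For the identification of this $L$-parameter with the one in \cite{Ar13}, see \cite{M14} and \cite{LuS20}. The orthogonal collapse of $[(2r+1)(2r-2)\cdots2]$ is
\[
[(2r+1)(2r-3)^2(2r-7)^2\cdots].
\]
It ends with $3^2$ for odd $r$ and with $1^2$ for even $r$. Transposing, we find that
\begin{equation}\label{stair}
\eta([(2r)(2r-2)\cdots2])\ \text{ is the partition \eqref{pI}.}
\end{equation}

We also need infinitesimal parameters. For an $L$-parameter or Arthur parameter, let $\lambda(\cdot)$ be its restriction to $W_F$, where $x\in W_F$ is sent to $\operatorname{diag}(|x|^{1/2},|x|^{-1/2})$ in each $\SL_2(\BC)$. For an irreducible representation $\sigma$, define $\lambda(\sigma)$ through its $L$-parameter. The following facts are in \cite{M09}, \cite{M14} and \cite{Mo17}.
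\begin{enumerate}
\item[(P1)] If $\sigma$ is a subquotient of $\rho\rtimes\sigma_0$, with $\rho$ and $\sigma_0$ irreducible, then $\lambda(\sigma)=\lambda(\rho)\oplus\lambda(\sigma_0)\oplus\lambda(\rho)^\vee$.
\item[(P2)] If $\sigma\in\Pi_\psi$, then $\lambda(\sigma)=\lambda(\psi)$.
\end{enumerate}

\subsection{Real places}
Let $a=\lceil n/2\rceil$. Decompose the real quadratic space of $G_n$ as $V^+\oplus V^-$, where the summands are definite of opposite signs and $\dim V^+=2a$. Let $D_\kappa$ be the parameter of the discrete series of $\PGL_2(\BR)$ of weight $2\kappa$. Put $m=n-b$. For integers $\kappa_1>\cdots>\kappa_m>b$, consider
\begin{equation}\label{psiR}
\psi=\bigoplus_{i=1}^m(D_{\kappa_i}\otimes S_1)\ \oplus\ (1\otimes S_{2b}).
\end{equation}
Its infinitesimal character is regular and integral. Let $z_i\in\CS_\psi$ be the class of the element that is $-1$ on $D_{\kappa_i}$ and $1$ on the other summands.

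Call $s\in\{\pm1\}^m$ \emph{admissible} if it has at most $a$ entries $+1$ and at most $n-a$ entries $-1$. For such $s$, choose mutually orthogonal planes $V_i\subset V^{s_i}$ and isotropic lines $X_i\subset V_i\otimes\BC$. The stabilizer $\mathfrak q_s$ of the flag $X_1\subset X_1\oplus X_2\subset\cdots$ is a parabolic subalgebra stable under the Cartan involution.

\begin{thm}[\cite{AJ87}, \cite{AMR18}]\label{AJ}
The packet of \eqref{psiR} has exactly one member $\sigma_s$ for each admissible $s$, and no others. The representation $\sigma_s$ is cohomologically induced from a character of $\mathfrak q_s$ in the good range, and
\[
\langle z_i,\sigma_s\rangle=(-1)^{n-i}s_i\qquad(1\le i\le m).
\]
\end{thm}

The signs $(-1)^{n-i}$ are those of the chamber in which all simple roots are non-compact; see \cite{CR15} and \cite{Tai17} for this normalization. The proof of Theorem \ref{main} uses only that the character determines $s$ and is independent of the $\kappa_i$.

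\begin{lem}\label{small}
Let $b\le\lfloor n/2\rfloor$, so that $m\ge a$. Put $s^*_i=+1$ for $i\le a$ and $s^*_i=-1$ for $a<i\le m$. Then $\sigma_{s^*}$ is a discrete series representation. Every element of the associated variety of its annihilator has Jordan type at most \eqref{pR}.
\end{lem}

\begin{proof}
The planes $V_1,\dots,V_a$ span $V^+$. So the real Levi subgroup of $\mathfrak q_{s^*}$ is compact, and $\sigma_{s^*}$ is a discrete series representation.

Let $X=X_1\oplus\cdots\oplus X_a$. Under $\Fg_\BC=\wedge^2V_\BC$, the $(-1)$-eigenspace of the Cartan involution is $(X\oplus\overline X)\wedge V^-_\BC$. Its intersection with the nilradical of $\mathfrak q_{s^*}$ is $X\wedge V^-_\BC$. The associated variety of the annihilator is the closure of the $G_n(\BC)$-saturation of this intersection (\cite{Vo91}, \cite{Ko98}).

An element $Y\in X\wedge V_\BC^-$ maps $\overline X$ into $V^-_\BC$, maps $V^-_\BC$ into $X$, and kills $X$. Hence
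\[
\operatorname{rank}Y\le2a,\qquad\operatorname{rank}Y^2\le a,\qquad Y^3=0 .
\]
These closed conditions say that the Jordan type of $Y$ is at most $[3^a1^{2n+1-3a}]$.
\end{proof}

\section{Arthur parameters concentrated at one place}\label{sec-global}

\subsection{The multiplicity formula}
Let $\tau$ be a cuspidal representation of symplectic type. We say that $\tau$ is \emph{hyperbolic} at $v$ if the parameter of $\tau_v$ has the form $\xi\oplus\xi^\vee$. In that case
\begin{equation}\label{epshyp}
\epsilon(\tfrac12,\tau_v)=\det\xi(-1).
\end{equation}
Consider a discrete parameter
\begin{equation}\label{psi}
\psi=(\tau_1,1)\boxplus\cdots\boxplus(\tau_m,1)\boxplus(1,2b).
\end{equation}
Let $z_i\in\CS_\psi$ be the involution attached to $(\tau_i,1)$. The elements $z_1,\dots,z_m$ generate $\CS_\psi$.

\begin{prop}\label{conc}
Suppose that every $\tau_i$ is hyperbolic at every place $v\neq w$. A restricted tensor product $\otimes_v\pi_v$, with $\pi_v\in\Pi_{\psi_v}$, lies in $\Pi_\psi(\epsilon_\psi)$ if and only if
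\[
\langle z_i,\pi_w\rangle=\epsilon(\tfrac12,\tau_i)\qquad(1\le i\le m).
\]
In particular, the automorphic packet is non-empty if some member of $\Pi_{\psi_w}$ satisfies these equations.
\end{prop}

\begin{proof}
For a general parameter, the value of $\epsilon_\psi$ on the involution attached to $(\tau_i,b_i)$ is
\[
\prod_{j\ne i}\epsilon(\tfrac12,\tau_i\times\tau_j)^{\min(b_i,b_j)}
\]
(see \cite[Chapter 8]{CL19}). The root number of a pair of symplectic representations is $1$ by \cite[Theorem 1.5.3]{Ar13}. For \eqref{psi} we thus get $\epsilon_\psi(z_i)=\epsilon(\frac12,\tau_i)$.

Let $v\ne w$, and let $\xi\oplus\xi^\vee$ be the parameter of $\tau_{i,v}$. Its invariant symplectic form is unique up to automorphism (\cite[Section 3]{GGP12}), so we may assume that $\xi$ and $\xi^\vee$ are Lagrangian. Let $t\in\BC^\times$ act by $t$ on $\xi$, by $t^{-1}$ on $\xi^\vee$, and trivially on the other summands of $\psi_v$. This defines a connected subgroup of the centralizer of $\psi_v$, and $t=-1$ gives $z_i$. Hence $z_i$ is trivial in $\CS_{\psi_v}$.

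The criterion now follows from Theorem \ref{thm-Arthur}. The last assertion holds because local packets are non-empty.
\end{proof}

\subsection{Proof of Theorems \ref{force} and \ref{main}(2)}
The next two sections prove the following existence result.

\begin{thm}\label{glob}
Let $w$ be a place of a number field $k$.
\begin{enumerate}
\item Suppose that $w$ is finite. Let $\phi$ be an irreducible symplectic representation of $W_{k_w}\times\SL_2(\BC)$ of dimension $2l$, and let $\varepsilon=\pm1$. There are infinitely many cuspidal representations $\tau$ of $\GL_{2l}(\BA)$ of symplectic type such that $\tau_w$ has parameter $\phi$, $\tau$ is hyperbolic at all $v\ne w$, and $\epsilon(\frac12,\tau)=\varepsilon$.
\item Suppose that $w$ is real. For every sufficiently large $\kappa$ there is a cuspidal representation $\tau$ of $\PGL_2(\BA)$ such that $\tau_w$ has parameter $D_\kappa$, $\tau$ is hyperbolic at all $v\ne w$, and $\epsilon(\frac12,\tau)=(-1)^\kappa$.
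\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{force}]
Write $\phi=\phi_1\oplus\cdots\oplus\phi_m$ with distinct irreducible symplectic summands, and let $z_i$ be the element of the local component group attached to $\phi_i$. Apply Theorem \ref{glob}(1) to $\phi_i$ and the sign $\langle z_i,\sigma\rangle$ to obtain $\tau_i$. The $\tau_i$ are distinct, so \eqref{psi} is a discrete parameter. Its localization at $w$ is the given one, which is elementary.

By Proposition \ref{conc}, the automorphic packet is non-empty, and each of its members satisfies $\langle z_i,\pi_w\rangle=\langle z_i,\sigma\rangle$ for all $i$. The $z_i$ generate $\CS_{\psi_w}$, so Theorem \ref{elem} gives $\pi_w\cong\sigma$. There are infinitely many choices of the $\tau_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
\emph{Case (I).} Choose a finite place $w$ of large residue characteristic, and put
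\[
\phi=\bigoplus_{1\le i\le r,\ i\ne b}1\otimes S_{2i}.
\]
The parameter $(\phi\otimes S_1)\oplus(1\otimes S_1\otimes S_{2b})$ is elementary, and its diagonal restriction is $S_2\oplus\cdots\oplus S_{2r}$. By Theorems \ref{elem} and \ref{unip}, its packet contains $\sigma_r$.

Theorem \ref{force} gives infinitely many non-empty automorphic packets in which every member has $\pi_w\cong\sigma_r$. These members are cuspidal, since $\sigma_r$ is supercuspidal. By Lemma \ref{local}(1), Theorem \ref{unip} and \eqref{stair}, every partition in $\Fp(\pi)$ is at most $\pmin$.

\emph{Case (R).} Choose a real place $w$ and put $m=n-b$. Choose large integers $\kappa_1>\cdots>\kappa_m>b$ with
\[
(-1)^{\kappa_i}=(-1)^{n-i}s_i^*,
\]
where $s^*$ is as in Lemma \ref{small}. There are infinitely many such choices. Let $\tau_i$ be given by Theorem \ref{glob}(2) for $\kappa_i$, and define $\psi$ by \eqref{psi}.

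By Proposition \ref{conc} and Theorem \ref{AJ}, the automorphic packet is non-empty and every member has $\pi_w\cong\sigma_{s^*}$. A discrete automorphic representation with a tempered local component is cuspidal (\cite{Wa84}, \cite{Cl93}), so every member is cuspidal. By Lemmas \ref{local}(2) and \ref{small}, every partition in $\Fp(\pi)$ is at most $\pmin$.

In both cases Proposition \ref{cusp} gives the reverse inequality for the partitions in $\Fp^m(\pi)$. Hence $\Fp^m(\pi)=\{\pmin\}$.
\end{proof}

\begin{rmk}
Over $\BQ$ the $\tau_i$ can be taken to come from elliptic cusp forms of level one. For $\SO_7$, the eigenforms of weights $20$ and $18$ satisfy the parity condition with $b=1$. The members of their packet have maximal partition $[3^21]$, whereas $\eta(\ul p(\psi))=[5\,1^2]$.
\end{rmk}

\section{Proof of Theorem \ref{glob}, $w$ finite}\label{sec-finite}

Put $H=G_l$ and write $\phi=\rho\otimes S_d$. The $L$-packet of $\phi$ on $H(k_w)$ consists of one square-integrable representation $\delta$. We must globalize $\delta$ while controlling every other place.

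Choose a finite place $u\ne w$ whose residue field has odd order $q\ge7$. A generator of the character group of $\mathbb F_q^\times$ is odd, its square is even, and both have order greater than $2$. We can therefore choose characters $\mu_1,\dots,\mu_l$ of $\mathbb F_q^\times$ with
\begin{equation}\label{mu}
\mu_i^2\ne1\quad(1\le i\le l),\qquad\prod_{i=1}^l\mu_i(-1)=\varepsilon\cdot\epsilon(\tfrac12,\phi).
\end{equation}
They define a character $\mu$ of the standard Iwahori subgroup $I_u$ of $H(k_u)$.

Let $K_\infty$ be a maximal compact subgroup of $H(k_\infty)$. Let $K_v$ be the standard hyperspecial subgroup at each finite $v\ne u,w$. Put $K^w=K_\infty\times I_u\times\prod K_v$, and extend $\mu$ trivially to the other factors. The group $H(k_w)$ acts unitarily on
\[
\CH=\{f\in L^2(H(k)\bs H(\BA)):\ f(gx)=\mu(x)f(g)\text{ for all }x\in K^w\}.
\]

\begin{lem}\label{weak}
The regular representation of $H(k_w)$ is weakly contained in $\CH$.
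\end{lem}

\begin{proof}
Since $H$ is split and adjoint, $H(k_\infty)$ acts faithfully on the connected symmetric space $H(k_\infty)/K_\infty$. The fixed set of a non-trivial element has measure zero. As $H(k)$ is countable, some point $x_0$ has trivial stabilizer in $H(k)$.

Fix $f_w\in C_c^\infty(H(k_w))$ and a compact set $C\subset H(k_w)$. Define $f^w$ on the remaining places as a product of three factors:
\begin{itemize}
\item the characteristic functions of the $K_v$, for finite $v\ne u,w$;
\item the function $\mu$ on $I_u$, extended by zero;
\item a non-zero bump function on $H(k_\infty)/K_\infty$, supported in a ball $U$ about $x_0$ of radius at most $1$.
\end{itemize}
Normalize it so that $\|f^w\|_2=1$. Put $f=f_w\otimes f^w$ and $P_f(g)=\sum_{\gamma\in H(k)}f(\gamma g)$. Then $P_f\in\CH$. For $h\in C$,
\[
\langle R(h)P_f,P_f\rangle=\sum_{\gamma\in H(k)}\int_{H(\BA)}f(\gamma gh)\overline{f(g)}\,dg .
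\]
The $\gamma$ that contribute lie in a compact subset of $H(\BA)$ independent of $U$ and $h$, hence in a fixed finite set. They also satisfy $\gamma U\cap U\ne\emptyset$. For small $U$ only $\gamma=1$ remains. The displayed coefficient then equals $\langle R(h)f_w,f_w\rangle$ for all $h\in C$.
\end{proof}

\begin{lem}\label{isol}
There is a discrete automorphic representation $\sigma$ of $H(\BA)$ that has a non-zero $(K^w,\mu)$-eigenvector and has parameter $(\tau,1)$, where $\tau_w$ has parameter $\phi$.
\end{lem}

\begin{proof}
By Lemma \ref{weak}, $\delta$ lies in the support of $\CH$. By Langlands' spectral decomposition, $\delta$ is then a limit, in the unitary dual of $H(k_w)$, of a sequence $\delta_j$ of the following kind. There are a parabolic subgroup $P_j$ and a unitary twist $\sigma_j$ of a discrete automorphic representation of its Levi subgroup such that $\Ind_{P_j}^H\sigma_j$ has a non-zero $(K^w,\mu)$-eigenvector and $\delta_j$ is a constituent of its component at $w$.

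By a \emph{segment} with centre $x\in\BR$ we mean a representation $\lambda(\rho'|\cdot|^x\otimes S_e)$, where $\rho'$ is an irreducible representation of $W_{k_w}$ with bounded image. We decompose $\lambda(\delta_j)$ into segments.

Apply Theorem \ref{thm-Arthur} and the classification of the discrete spectrum of general linear groups \cite{MW89} to $\sigma_j$. By (P1) and (P2),
\[
\lambda(\delta_j)=\bigoplus_{(\tau,c)}\lambda(\tau_w\otimes S_c).
\]
The sum runs over a finite list of pairs, with $\tau$ unitary cuspidal of degree at most $2l$, and we identify $\tau_w$ with its parameter. If $P_j\ne H$, the list has at least two entries. By the Luo--Rudnick--Sarnak bounds at all places (\cite{MS04}), $\tau_w$ is a sum of terms $\rho'|\cdot|^x\otimes S_{d'}$ with
\[
|x|\le\theta:=\frac12-\frac1{4l^2+1}.
\]
By the Clebsch--Gordan rule, each such term contributes $\min(d',c)$ segments with centre $x$.

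The cuspidal support map is continuous on the unitary dual (\cite{Ta88}). By (P1), after passing to a subsequence, we may label the irreducible constituents of $\lambda(\delta_j)$ so that they converge to those of
\[
\lambda(\delta)=\rho|\cdot|^{\frac{d-1}2}\oplus\rho|\cdot|^{\frac{d-3}2}\oplus\cdots\oplus\rho|\cdot|^{\frac{1-d}2}.
\]
We may also assume that the partition of the labels into segments does not depend on $j$. In the limit we obtain a partition of $\{\frac{d-1}2,\dots,\frac{1-d}2\}$ into strings of consecutive elements. Their centres lie in $\frac12\BZ$ and have absolute value at most $\theta$, so they are all $0$. Two such strings would meet. Hence there is only one segment.

It follows that $P_j=H$ and that $\sigma_j$ has a simple parameter $(\tau,c)$. Moreover $\tau_w=\rho_j\otimes S_{d'}$ with $\{d',c\}=\{d,1\}$, where $\rho_j$ is an unramified twist of $\rho$ tending to $\rho$. Since $\tau$ is self-dual, so is $\rho_j$. Only finitely many unramified twists of $\rho$ are self-dual, so $\rho_j=\rho$ for large $j$.

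Suppose that $c=d>1$ for infinitely many $j$. By Theorem \ref{elem}, the packet of $\rho\otimes S_1\otimes S_d$ has one member. By \cite[Proposition 7.4.1]{Ar13}, this member has a non-tempered $L$-parameter, so it differs from $\delta$. Points of the unitary dual are closed, and hence this constant subsequence cannot converge to $\delta$. Thus $c=1$ for large $j$, and we take $\sigma=\sigma_j$.
\end{proof}

It remains to examine $\tau$ away from $w$. It is of symplectic type. For each $v$, the component $\sigma_v$ is a constituent of a standard module whose $L$-parameter is that of $\tau_v$.

Let $v\ne u,w$, finite or infinite. Then $\sigma_v$ is spherical. So is the standard module, and by the Iwasawa decomposition so is its tempered inducing datum. The parameter of $\tau_v$ is therefore a sum of pairs $|\cdot|^z\oplus|\cdot|^{-z}$. Hence $\tau$ is hyperbolic at $v$, with local root number $1$ by \eqref{epshyp}.

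The representation $\sigma_u$ contains the character $\mu$ of $I_u$. It is thus a subquotient of a principal series induced from characters extending $\mu_1,\dots,\mu_l$ (\cite{MP96}). By (P1), the infinitesimal parameter of $\tau_u$ is a sum of characters extending the $\mu_i^{\pm1}$. Since $\mu_i^2\ne1$, no irreducible summand of the parameter of $\tau_u$ is self-dual. That parameter is therefore $\xi\oplus\xi^\vee$, with $\det\xi(-1)=\prod_i\mu_i(-1)$. By \eqref{epshyp} and \eqref{mu},
\[
\epsilon(\tfrac12,\tau)=\epsilon(\tfrac12,\phi)\prod_{i=1}^l\mu_i(-1)=\varepsilon .
\]
Finally, $u$ is the only finite place other than $w$ at which $\tau$ ramifies. Varying $u$ gives infinitely many $\tau$. This proves Theorem \ref{glob}(1).

\section{Proof of Theorem \ref{glob}, $w$ real}\label{sec-real}

Let $H=\PGL_2$, with standard maximal compact subgroups $K_v$. Let $f_\kappa$ be the matrix coefficient of a unit lowest weight vector in the discrete series of $H(k_w)$ of weight $2\kappa$. It vanishes off the identity component. On the identity component,
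\[
|f_\kappa(g)|=\cosh(t(g)/2)^{-2\kappa},
\]
where $t(g)$ is the hyperbolic distance from $K_w$ to $gK_w$. For $\kappa\ge2$ this function is integrable.

Fix a continuous, compactly supported function $f^w$ on the remaining places that is bi-invariant under $\prod_{v\ne w}K_v$ and satisfies $f^w(1)=1$. As in Lemma \ref{weak}, choose $g_0\in H(k_w)$ such that $g_0K_w$ has trivial stabilizer in $H(k)$. Put
\[
P_\kappa(g)=\sum_{\gamma\in H(k)}(f_\kappa\otimes f^w)(g_0^{-1}\gamma g).
\]
The function $|f_\kappa\otimes f^w|$ and its left translates by a small neighbourhood of $1$ have a common integrable majorant. Comparison of the sum with an integral shows that $P_\kappa$ converges absolutely and is continuous and bounded. In particular it is square-integrable on $H(k)\bs H(\BA)$.

At $g=g_0$ the term $\gamma=1$ equals $1$. Every other term tends to $0$ as $\kappa\to\infty$, and is bounded by its absolute value for $\kappa=2$. By dominated convergence, $P_\kappa(g_0)\to1$. Hence $P_\kappa\ne0$ for all large $\kappa$.

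The function $P_\kappa$ is right invariant under $\prod_{v\ne w}K_v$. By Schur orthogonality it is isotypic under $H(k_w)$ for the discrete series of weight $2\kappa$. That representation is not a local component of the continuous or the one-dimensional spectrum of $H$, so $P_\kappa$ is cuspidal.

Let $\tau$ be an irreducible cuspidal representation onto which $P_\kappa$ projects non-trivially. Then $\tau_w$ has parameter $D_\kappa$, with root number $(-1)^\kappa$. At every other place $\tau$ is spherical, hence hyperbolic with local root number $1$. This proves Theorem \ref{glob}(2).

\section{Packets with a residual member}\label{sec-res}

A general parameter of Saito--Kurokawa type has the form
\[
\psi=\phi\boxplus(\chi,2),\qquad\phi=(\tau_1,1)\boxplus\cdots\boxplus(\tau_m,1),\qquad\chi^2=1 .
\]
Write $L(s,\phi\times\chi)=\prod_iL(s,\tau_i\otimes\chi)$ for the completed $L$-function.

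Let $\sigma$ be a cuspidal representation of $G_{n-1}(\BA)$ with parameter $\phi$, and consider the Eisenstein series on $G_n(\BA)$ induced from $\chi|\cdot|^s\otimes\sigma$. Its normalized local intertwining operators are holomorphic and non-zero at $s=\frac12$ by \cite[Section 5]{JZ20}. Up to $\epsilon$-factors, the normalizing factor is
\[
\frac{L(s,\phi\times\chi)\,L(2s,1)}{L(s+1,\phi\times\chi)\,L(2s+1,1)} .
\]
The Eisenstein series therefore has a pole at $s=\frac12$ exactly when $L(\frac12,\phi\times\chi)\ne0$. This condition does not depend on $\sigma$.

\begin{prop}\label{res}
Let $n\ge2$. The packet $\Pi_\psi(\epsilon_\psi)$ has a non-cuspidal member if and only if $L(\frac12,\phi\times\chi)\ne0$. In that case some member $\pi$ has $\Fp^m(\pi)=\{[(2n-1)\,1^2]\}$.
\end{prop}

\begin{proof}
Suppose that some member is not cuspidal, and let $\rho_1\otimes\cdots\otimes\rho_t\otimes\sigma$, with $t\ge1$, be its cuspidal support. Let $\Sigma$ be the isobaric representation attached to the parameter of $\sigma$. By the theorem of Jacquet and Shalika \cite{JS81},
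\[
\boxplus_{j=1}^t(\rho_j\boxplus\rho_j^\vee)\boxplus\Sigma
=\tau_1\boxplus\cdots\boxplus\tau_m\boxplus\chi|\cdot|^{1/2}\boxplus\chi|\cdot|^{-1/2}.
\]
Each $\tau_i$ is self-dual and occurs once on the right, so it is none of the $\rho_j$. Hence $t=1$, $\rho_1=\chi|\cdot|^{\pm1/2}$, and $\sigma$ has parameter $\phi$. By Langlands' theory, the member lies in the space of residues at $s=\frac12$ of the Eisenstein series above. Thus $L(\frac12,\phi\times\chi)\ne0$.

Conversely, assume this non-vanishing. Take for $\sigma$ the globally generic cuspidal representation with parameter $\phi$ given by descent \cite{GRS11}. The residues at $s=\frac12$ form a non-zero space of square-integrable forms. Its irreducible summands belong to $\Pi_\psi(\epsilon_\psi)$, because the Satake parameters determine $\psi$. Let $\pi$ be one of them.

The constant term of $\pi$ along the parabolic with Levi subgroup $\GL_1\times G_{n-1}$ is non-zero, and its restriction to $G_{n-1}(\BA)$ takes values in $\sigma$. So it has a non-zero Whittaker coefficient on $G_{n-1}$. This composite integral is a coefficient $\CF_{h,u}(\pi)$, where $h$ takes the value $2$ on every simple root of $G_n$ and $u$ is regular nilpotent in the Lie algebra of $G_{n-1}$. Theorem \ref{GGS}(1) gives $[(2n-1)\,1^2]\in\Fp(\pi)$. By the upper bound of \cite{JL21}, this is the largest element of $\Fp(\pi)$.
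\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
If the packet has a cuspidal member, apply Proposition \ref{cusp}. Otherwise apply Proposition \ref{res}. The partition $\pmin$ has at least three parts, so $[(2n-1)\,1^2]\ge\pmin$.
\end{proof}

Proposition \ref{res} shows that the upper bound of Jiang and Liu is attained whenever $L(\frac12,\phi\times\chi)\neq0$. Theorem \ref{main} shows that other packets with the same Arthur $\SL_2$ reach only $\pmin$, and that no non-empty packet of this type is smaller.

\begin{thebibliography}{AIMV26}

\bibitem[AIMV26]{AIMV26} J. Adams, A. Ionov, L. Mason-Brown and D. Vogan, \emph{The unitarity of Arthur packets for real reductive groups}, arXiv:2606.01609.

\bibitem[AJ87]{AJ87} J. Adams and J. Johnson, \emph{Endoscopic groups and packets of non-tempered representations}, Compositio Math. 64 (1987).

\bibitem[AMR18]{AMR18} N. Arancibia, C. M{\oe}glin and D. Renard, \emph{Paquets d'Arthur des groupes classiques et unitaires}, Ann. Fac. Sci. Toulouse Math. 27 (2018).

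\bibitem[Ar13]{Ar13} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.

\bibitem[AC26]{AC26} H. Atobe and D. Ciubotaru, \emph{Endoscopic transfer and the wavefront upper bound conjecture}, arXiv:2602.22504.

\bibitem[BS91]{BS91} M. Burger and P. Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).

\bibitem[CL19]{CL19} G. Chenevier and J. Lannes, \emph{Automorphic forms and even unimodular lattices}, Springer, 2019.

\bibitem[CR15]{CR15} G. Chenevier and D. Renard, \emph{Level one algebraic cusp forms of classical groups of small rank}, Mem. Amer. Math. Soc. 237 (2015).

\bibitem[CMO24]{CMO24} D. Ciubotaru, L. Mason-Brown and E. Okada, \emph{The wavefront sets of unipotent supercuspidal representations}, Algebra Number Theory 18 (2024).

\bibitem[Cl93]{Cl93} L. Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. 72 (1993).

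\bibitem[GGP12]{GGP12} W. T. Gan, B. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

\bibitem[GRS11]{GRS11} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[GGS17]{GGS17} R. Gomez, D. Gourevitch and S. Sahi, \emph{Generalized and degenerate Whittaker models}, Compos. Math. 153 (2017).

\bibitem[GGS21]{GGS21} R. Gomez, D. Gourevitch and S. Sahi, \emph{Whittaker supports for representations of reductive groups}, Ann. Inst. Fourier 71 (2021).

\bibitem[ILM17]{ILM17} A. Ichino, E. Lapid and Z. Mao, \emph{On the formal degrees of square-integrable representations of odd special orthogonal and metaplectic groups}, Duke Math. J. 166 (2017).

\bibitem[JS81]{JS81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. 103 (1981).

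\bibitem[J14]{J14} D. Jiang, \emph{Automorphic integral transforms for classical groups I: endoscopy correspondences}, Contemp. Math. 614 (2014).

\bibitem[JL16]{JL16} D. Jiang and B. Liu, \emph{Fourier coefficients for automorphic forms on quasisplit classical groups}, arXiv:1412.7553.

\bibitem[JL18]{JL18} D. Jiang and B. Liu, \emph{On cuspidality of global Arthur packets for symplectic groups}, arXiv:1601.01665.

\bibitem[JL21]{JL21} D. Jiang and B. Liu, \emph{On wave front sets of global Arthur packets of classical groups: upper bound}, arXiv:2107.14429.

\bibitem[JZ20]{JZ20} D. Jiang and L. Zhang, \emph{Arthur parameters and cuspidal automorphic modules of classical groups}, Ann. of Math. 191 (2020).

\bibitem[Ko98]{Ko98} T. Kobayashi, \emph{Discrete decomposability of the restriction of $A_{\mathfrak q}(\lambda)$ with respect to reductive subgroups III}, Invent. Math. 131 (1998).

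\bibitem[LS26]{LS26} B. Liu and F. Shahidi, \emph{On Jiang's wavefront sets conjecture for representations in local Arthur packets}, arXiv:2603.13465.

\bibitem[LuS20]{LuS20} J. Lust and S. Stevens, \emph{On depth zero $L$-packets for classical groups}, Proc. Lond. Math. Soc. 121 (2020).

\bibitem[Ma87]{Ma87} H. Matumoto, \emph{Whittaker vectors and associated varieties}, Invent. Math. 89 (1987).

\bibitem[M06]{M06} C. M{\oe}glin, \emph{Sur certains paquets d'Arthur et involution d'Aubert--Schneider--Stuhler g\'en\'eralis\'ee}, Represent. Theory 10 (2006).

\bibitem[M09]{M09} C. M{\oe}glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory 19 (2009).

\bibitem[M14]{M14} C. M{\oe}glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. 614 (2014).

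\bibitem[MW87]{MW87} C. M{\oe}glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).

\bibitem[MW89]{MW89} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).

\bibitem[Mo17]{Mo17} A. Moussaoui, \emph{Centre de Bernstein dual pour les groupes classiques}, Represent. Theory 21 (2017).

\bibitem[MP96]{MP96} A. Moy and G. Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).

\bibitem[MS04]{MS04} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$}, Geom. Funct. Anal. 14 (2004).

\bibitem[PS83]{PS83} I. Piatetski-Shapiro, \emph{On the Saito--Kurokawa lifting}, Invent. Math. 71 (1983).

\bibitem[Ta88]{Ta88} M. Tadi\'c, \emph{Geometry of dual spaces of reductive groups (non-archimedean case)}, J. Analyse Math. 51 (1988).

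\bibitem[Tai17]{Tai17} O. Ta\"{\i}bi, \emph{Dimensions of spaces of level one automorphic forms for split classical groups using the trace formula}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem[Vo91]{Vo91} D. Vogan, \emph{Associated varieties and unipotent representations}, in Harmonic analysis on reductive groups, Progr. Math. 101, 1991.

\bibitem[W91]{W91} J.-L. Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. 3 (1991).

\bibitem[W18]{W18} J.-L. Waldspurger, \emph{Repr\'esentations de r\'eduction unipotente pour $\SO(2n+1)$, III: exemples de fronts d'onde}, Algebra Number Theory 12 (2018).

\bibitem[Wa84]{Wa84} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in Operator algebras and group representations II, Pitman, 1984.

\end{thebibliography}

\end{document}
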